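\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}[example]{Remark}
\newtheorem{definition}[example]{Definition}
\theoremstyle{plain}
\newtheorem{proposition}[example]{Proposition}
\newtheorem{corollary}[example]{Corollary}
\newtheorem{theorem}[example]{Theorem}
\newtheorem{lemma}[example]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coh}{Coh}
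\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[The equivariant Quillen--Lichtenbaum conjecture]{$K$-theory of gerbes and the equivariant Quillen--Lichtenbaum conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the equivariant Quillen--Lichtenbaum conjecture, in the optimal range, for faithful actions of arbitrary linear algebraic groups on smooth complex varieties. We also prove it for regular Deligne--Mumford stacks with trivial generic stabilizer, tame or wild. As an application we determine the integral equivariant $K$-groups of a faithful action of a finite group on a smooth projective complex $d$-fold in all positive degrees $n\ge d-2$. Nothing is assumed about the quotient or the ramification.
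\end{abstract}

\maketitle

\section{Introduction}

Suppose that a finite group $G$ acts faithfully on a smooth variety $X$ of dimension $d$. The groups $K_n^G(X)$ are known integrally when the ramification is simple. Ellingsrud and L{\o}nsted \cite{EL} treated curves. Dhillon and Kobyzev \cite{DK} treated tame actions with smooth quotient and normal crossing branch divisor, by identifying $[X/G]$ with a root stack. Their hypotheses force all stabilizers to be abelian. For a general action there is the decomposition of Vistoli \cite{V}, but it requires inverting $|G|$. What is missing is the torsion, or more precisely $K$-theory with finite coefficients.

Without a group, finite coefficients are governed by the Quillen--Lichtenbaum conjecture, a consequence of the theorem of Rost and Voevodsky \cite{Vo}. Its equivariant form asks the following. Let $G$ be a complex linear algebraic group with maximal compact subgroup $M$. Is the map
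\begin{equation}\label{e:comparison}
K_n^G(X;\ZZ/m)\longrightarrow KU_M^{-n}(X(\CC);\ZZ/m)
\end{equation}
bijective for $n\ge d-1$ and injective for $n=d-2$? Thomason \cite{T3} proved that \eqref{e:comparison} becomes bijective once the Bott element is inverted; see also \cite{HH,HP}. Krishna took up the conjecture in \cite{Kr1,Kr2}, and \cite[Theorem 8.10]{Kr2} proves it for connected groups acting on smooth projective varieties, by reduction to a torus. As far as we know, it has not been proved for general finite groups. Non-equivariant refinements are studied in \cite{AE,W}.

Our first result, Theorem \ref{t:topological}, proves the conjecture for every faithful action of every linear algebraic group. There is a version over any field of characteristic zero (Theorem \ref{t:groups}). The second result, Theorem \ref{t:orbifold}, is the corresponding statement for regular Deligne--Mumford stacks with trivial generic stabilizer. These need not be tame, global quotients, or defined over a field. The residue characteristic is dealt with in Theorem \ref{t:p}.

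Over $\CC$ these results answer the question we started with, in a range of degrees. If $G$ is finite and $X$ is projective, then for $n\ge\max(1,d-2)$
\[
K_n^G(X)\;\cong\;\bigoplus_{[g]}\bigl(K_n(X^g)\otimes\QQ\bigr)^{C(g)}\;\oplus\;(\QQ/\ZZ)^{b}\;\oplus\;\Tors KU_G^{-n}(X(\CC)),
\]
where $b$ is a sum of Betti numbers of the varieties $X^g/C(g)$. This is Theorem \ref{t:integral}. For surfaces and threefolds it covers every $n\ge1$.

Let us explain the difficulty. Localization reduces the $K$-theory of a scheme to that of its residue fields. For a stack it leads instead to division algebras, and every Brauer class of a complex function field can occur. The Quillen--Lichtenbaum bound is not known for a general division algebra; see \cite{KL} for the motivic cohomology involved. We get around this by using the normal directions. The stabilizer of a point of codimension $r$ acts faithfully on a normal space of rank $r$, and we show that a faithful bundle of rank $r$ on a gerbe limits the loss to $r$ degrees (Theorems \ref{t:gerbe} and \ref{t:affine}). The cohomological dimension of the residue field has dropped by the same amount.

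The estimate for gerbes is proved with $\ZZ/\ell$ coefficients, by induction on the order of the stabilizer. An argument of Brauer--Witt type reduces us to $\ell$-groups. For these the Euler class of the bundle is nilpotent modulo $\ell$, so the gerbe is controlled by the complement of the zero section, where the stabilizers are smaller. This is the situation opposite to Segal's localization theorem \cite{Se}, where the Euler class is invertible. Trading codimension against the rank of a faithful bundle is familiar from essential dimension \cite{BRV}, as is the passage to a finite subgroup of a torus normalizer \cite{CGR}. For tame finite groups over a field, one could also combine destackification \cite{BR} with the root stack formula of \cite{DK}. Our proof uses no birational modification, and so it applies equally to wild and arithmetic stacks.

We do not obtain the optimal range for actions with a kernel; Remark \ref{r:kernel} gives a weaker one. Proposition \ref{p:suslin} explains why. Already for threefolds, that case would imply Suslin's conjecture that $SK_1$ vanishes for division algebras over their function fields.

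Section \ref{s:local} collects the localization arguments and the known results on fields. Section \ref{s:gerbes} proves the estimate for gerbes. In Section \ref{s:stacks} we deduce the comparison theorems for stacks. Section \ref{s:complex} contains the applications to complex varieties.

\section*{Notations and conventions}
\begin{tabular}{cl}
$\ell$ & a prime number\\
$\kappa_s$, $\bar\kappa$ & a separable closure and an algebraic closure of a field $\kappa$\\
$\cd(\kappa)$ & the cohomological $\ell$-dimension of $\kappa$\\
$K'(\sX)$ & the $G$-theory spectrum $K(\Coh\sX)$ of a noetherian stack\\
$K(\sX)$ & the same spectrum, when $\sX$ is regular\\
$K^G(X)$ & the spectrum $K([X/G])$, with homotopy groups $K_n^G(X)$\\
$\sG_x$, $\kappa(x)$ & the residual gerbe and the residue field of a point $x$\\
$\Phi(E)$ & the fibre of Bott inversion on $E/\ell$, see \S\ref{ss:level}\\
$C(g)$ & the centralizer of $g$
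\end{tabular}

\medskip
Stacks are noetherian with separated diagonal and affine stabilizers. Varieties are separated. The stabilizer of a point or of a gerbe always means the geometric stabilizer. For smooth $X$, the spectrum $K^G(X)$ is also the $K$-theory of equivariant vector bundles \cite{T2}.

\section{Localization and Bott inversion}\label{s:local}

\subsection{The level of a spectrum}\label{ss:level}

Let $L$ be Bousfield localization with respect to $KU$. By \cite{Bo} it is given by smashing with a fixed spectrum, and $L(E/\ell)$ is obtained from $E/\ell$ by inverting the Adams periodicity map. For $K$-theory spectra this is the Bott inversion of \cite{T1}. Put
\[
\Phi(E)=\operatorname{fibre}\bigl(E/\ell\to L(E/\ell)\bigr).
\]
The functor $\Phi$ is again given by smashing with a fixed spectrum. The groups $\pi_i\Phi(E)$ are killed by $\ell^2$.

\begin{definition}
A spectrum $E$ has \emph{level at most $e$} if $\pi_i\Phi(E)=0$ for all $i\ge e-2$.
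\end{definition}

This is a one-prime version of the Lichtenbaum--Quillen dimension of \cite{AE}. Since $E/\ell^\nu$ is an iterated extension of copies of $E/\ell$, the condition says that for every $\nu$ the map
\[
\pi_n(E/\ell^\nu)\longrightarrow\pi_nL(E/\ell^\nu)
\]
is bijective for $n\ge e-1$ and injective for $n=e-2$.

\begin{lemma}\label{l:nilpotent}
Let $f\colon E\to E$ be a map, some power of which is divisible by $\ell$ in the ring $[E,E]$. If the cone of $f$ has level at most $e$, then so does $E$.
\end{lemma}

\begin{proof}
Some power of $f$ is divisible by $\ell^2$, so $f$ is nilpotent on $\pi_i\Phi(E)$. For $i\ge e-2$ it is also surjective, because $\pi_i\Phi$ of the cone vanishes.
\end{proof}

We use the following results on fields.

\begin{theorem}\label{t:fields}
Let $\kappa$ be a field.
\begin{enumerate}[(i)]
\item If $\operatorname{char}\kappa\ne\ell$ and $\cd(\kappa)<\infty$, then $K(\kappa)$ has level at most $\cd(\kappa)$.
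\item If $\operatorname{char}\kappa=p$ and $[\kappa:\kappa^p]\le p^d$, then $K_n(\kappa;\ZZ/p)=0$ for $n>d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is the Quillen--Lichtenbaum conjecture for fields. It follows from \cite{Vo}, the motivic spectral sequence and \cite{T1}; see \cite{RO} and \cite[\S6]{CM}. For (ii), the group $K_n(\kappa;\ZZ/p)$ is the group of logarithmic $n$-forms by \cite{GL}, and $\Omega^n_\kappa=0$ for $n>d$.
\end{proof}

We also recall from \cite[II.4]{S} that, for an extension $\lambda/\kappa$ of fields of characteristic different from $\ell$,
\begin{equation}\label{e:cd}
\cd(\lambda)\le\cd(\kappa)+\trdeg(\lambda/\kappa).
\end{equation}

\subsection{Residual gerbes}

Let $x$ be a point of a stack $\sX$. A dense open substack of the reduced closure of $x$ is a gerbe over an integral scheme. Its generic fibre is the residual gerbe $\sG_x$, a gerbe over the field $\kappa(x)$; see \cite[\S11]{LMB}.

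By a \emph{homology functor} we mean a functor $h(E)=\pi_i(E\wedge A)$ on spectra, where $i$ and the $\ell$-local spectrum $A$ are fixed. The two cases we need are $\pi_i\Phi(E)$ and $\pi_i(E/\ell)$.

\begin{lemma}\label{l:devissage}
Let $h$ be a homology functor. If $h(K(\sG_x))=0$ for every point $x$ of $\sX$, then $h(K'(\sX))=0$.
\end{lemma}

\begin{proof}
By d\'evissage and noetherian induction, we may assume that $\sX$ is reduced and that the lemma holds for its proper closed substacks. Let $x$ be a generic point. For every open neighbourhood $\sU$ of $x$, the localization sequence \cite{Q} shows that $h(K'(\sX))\to h(K'(\sU))$ is injective. The filtered colimit of the spectra $K'(\sU)$ is $K(\sG_x)$, and $h$ commutes with filtered colimits.
\end{proof}

Coherent sheaves on a gerbe $\sG$ over a field are locally free and of finite length. So d\'evissage gives
\begin{equation}\label{e:simple}
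K(\sG)\simeq\bigoplus_S K(\End S),
\end{equation}
where $S$ runs over the simple objects of $\Coh\sG$.

\begin{definition}
An \emph{orbifold} is a regular noetherian Deligne--Mumford stack with finite inertia whose generic points have trivial stabilizers. We do not assume tameness.
\end{definition}

For a point $x$ of an orbifold, let $N_x$ be the restriction to $\sG_x$ of the conormal sheaf of the reduced closure of $x$.

\begin{lemma}\label{l:normal}
The bundle $N_x$ has rank $\codim x$. If $\operatorname{char}\kappa(x)\ne\ell$, then no element of order $\ell$ in the stabilizer of $x$ acts trivially on $N_x$.
\end{lemma}

\begin{proof}
Over the strict henselization of the coarse space at $x$, the orbifold is $[\Spec R/H]$; see \cite[Lemma 2.2.3]{AV}. Here $(R,\fm)$ is a regular local ring, and the stabilizer $H$ acts trivially on $R/\fm$. It acts faithfully on $R$, because the generic stabilizer is trivial. The fibre of $N_x$ is $\fm/\fm^2$, which gives the rank.

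Suppose that $g\in H$ has order $\ell$ and acts trivially on $\fm/\fm^2$. Then it acts trivially on every $\fm^i/\fm^{i+1}$. As $\ell$ is invertible, it acts trivially on every $R/\fm^i$, and hence on $R$. This is a contradiction.
\end{proof}

\section{Coherent sheaves on gerbes}\label{s:gerbes}

\subsection{Preliminary results}

A \emph{finite gerbe} will mean a Deligne--Mumford gerbe $\sG$ of finite type over a field $\kappa$. A point of $\sG$ over $\kappa_s$ determines an extension of profinite groups
\[
1\to H\to\Pi\to\Gamma\to1,
\]
where $H$ is the stabilizer and $\Gamma=\operatorname{Gal}(\kappa_s/\kappa)$. Descent identifies $\Coh\sG$ with the category $\Rep(\Pi)$ of finite-dimensional $\kappa_s$-vector spaces with a continuous semilinear action of $\Pi$.

An open subgroup $\Pi'\subset\Pi$ defines a finite gerbe $\sG'$ over a finite separable extension of $\kappa$, together with a representable finite \'etale map $f\colon\sG'\to\sG$. The functors $f^*$ and $f_*$ are restriction and induction. Thus $f_*f^*$ is the tensor product with $\kappa_s[\Pi/\Pi']$.

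There is an open normal subgroup $\Pi_0\subset\Pi$ with $\Pi_0\cap H=1$. If $Q=\Pi/\Pi_0$ and $\lambda$ is the fixed field of $\Pi_0$, then $\sG=[\Spec\lambda/Q]$. In particular the results of \cite{T2} apply to vector bundles over $\sG$.

\begin{example}\label{ex:heisenberg}
Let $a_1,b_1,\dots,a_r,b_r$ be units on a smooth complex variety $Y$. Extracting their $n$th roots gives a $\mu_n^{2r}$-torsor $\widetilde Y\to Y$. Let $G$ be the Heisenberg extension of $\mu_n^{2r}$ by $\mu_n$, and $W$ its standard representation of dimension $n^r$. Consider the equivariant sheaves on $\widetilde Y$ on which $\mu_n$ acts as it does on $W$. They form a direct factor of $\Coh[\widetilde Y/G]$. This factor is the category of modules over the algebra obtained from $\End(W)\otimes\sO_{\widetilde Y}$ by descent, which is the product of the symbol algebras $(a_i,b_i)_n$.

By \cite{MS}, every Brauer class of $\CC(Y)$ is of this form after shrinking $Y$. Moreover $[\widetilde Y/G]$ is a closed substack of the orbifold $[\widetilde Y\times W/G]$. So arbitrary division algebras appear in \eqref{e:simple}, even for residual gerbes of orbifolds.
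\end{example}

\subsection{An induction lemma}

In this subsection the characteristic is arbitrary. It may equal $\ell$, and it may divide $|H|$.

\begin{proposition}\label{p:induction}
Let $\sG$ be a finite gerbe over $\kappa$ and $h$ a homology functor. Suppose that $h(K(\sP))=0$ whenever $\sP$ is a finite gerbe over a separable algebraic extension of $\kappa$, with an $\ell$-group as stabilizer and with a representable $\kappa$-morphism to $\sG$. Then $h(K(\sG))=0$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\kappa'/\kappa$ be a finite separable extension of degree prime to $\ell$. Pullback followed by pushforward is multiplication by the degree, so $h(K(\sG))\to h(K(\sG_{\kappa'}))$ is injective. Passing to the colimit, we may replace $\kappa$ by the fixed field of a Sylow pro-$\ell$ subgroup of $\Gamma$. So we assume that $\Gamma$ is a pro-$\ell$ group.

\emph{Step 2.} Choose $Q=\Pi/\Pi_0$ as above. Solomon's induction theorem \cite[Theorem 8.10]{I} gives an identity of characters
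\[
a\cdot1_Q=\sum_j a_j\Ind_{E_j}^Q1_{E_j},\qquad a,a_j\in\ZZ,\quad\ell\nmid a,
\]
in which each $E_j$ has a cyclic normal subgroup $C_j$ of order prime to $\ell$ and of $\ell$-power index. The corresponding identity of permutation modules holds in the Grothendieck group of $\QQ[Q]$-modules. By reduction of lattices it holds in the Grothendieck group of $\FF_p[Q]$-modules for every $p$.

Let $\Pi_j\subset\Pi$ be the preimage of $E_j$, and $f_j\colon\sG_j\to\sG$ the associated map. Extending scalars from the prime field to $\kappa_s$, we get $a=\sum a_j\bigl[\kappa_s[\Pi/\Pi_j]\bigr]$ in $K_0(\sG)$. Hence $a=\sum a_jf_{j*}f_j^*$ on $h(K(\sG))$. As $a$ is invertible there, it is enough to treat each $\sG_j$.

The kernel $C$ of $\Pi_j\to(E_j/C_j)\times\Gamma$ lies in $H$, and it embeds in $C_j$ because $H\cap\Pi_0=1$. The quotient $\Pi_j/C$ is a pro-$\ell$ group, so a Sylow pro-$\ell$ subgroup $\Lambda$ of $\Pi_j$ maps isomorphically onto it. We may therefore assume that
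\[
\Pi=C\rtimes\Lambda,
\]
where $C\subset H$ is cyclic and $\Lambda$ is an open pro-$\ell$ subgroup.

\emph{Step 3.} For $V\in\Rep(\Pi)$ and $\chi\in\Hom(C,\kappa_s^\times)$, let $V_\chi$ be the eigenspace. For $\gamma\in\Lambda$ we have $\gamma V_\chi=V_{\gamma\chi}$, where
\[
(\gamma\chi)(c)=\gamma\bigl(\chi(\gamma^{-1}c\gamma)\bigr).
\]
So $\bigoplus V_\chi$ is a subobject of $V$. It is non-zero if $V$ is, since $\kappa_s$ contains all roots of unity. The full subcategory $\mathbf A$ of objects with $V=\bigoplus V_\chi$ thus contains all simple objects. It is closed under subobjects, quotients and finite sums, so $K(\mathbf A)\simeq K(\sG)$ by d\'evissage.

Let $\chi$ run over representatives of the $\Lambda$-orbits, and let $\Lambda_\chi$ be the stabilizer of $\chi$. The functor
\[
\mathbf A\longrightarrow\prod_\chi\Rep(\Lambda_\chi),\qquad V\longmapsto(V_\chi),
\]
is an equivalence. Its inverse lets $C$ act through $\chi$ and induces from $C\rtimes\Lambda_\chi$. Each $\Lambda_\chi$ is an open pro-$\ell$ subgroup of $\Pi$, so it defines a gerbe $\sP_\chi$ as in the statement. Hence $h(K(\sG))=\bigoplus h(K(\sP_\chi))=0$.
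\end{proof}

\subsection{Finite stabilizers}

\begin{lemma}\label{l:euler}
Let $\sP$ be a finite gerbe over a field $\kappa$ of characteristic different from $\ell$, whose stabilizer $P$ is an $\ell$-group. If $u\in K_0(\sP)$ has rank zero, then $u^{|P|}\in\ell K_0(\sP)$.
\end{lemma}

\begin{proof}
Galois descent gives $\Hom_P(V,W)=\kappa_s\otimes_\kappa\Hom_\Pi(V,W)$. As $\kappa_s[P]$ is semisimple, distinct simple objects of $\Rep(\Pi)$ have no common constituent on restriction to $P$. So $K_0(\sP)$ is a subring of the representation ring of $P$ over $\kappa_s$. Characters, or Brauer characters in positive characteristic, embed the latter in the ring of functions $P\to\ZZ[\zeta]$. Here $\zeta\neq1$ is a root of unity of large $\ell$-power order.

Consider $F(t)=\prod_{g\in P}(t-u(g))$. Then $F(u)=0$. The automorphism $\zeta\mapsto\zeta^a$ sends $u(g)$ to $u(g^a)$, so $F\in\ZZ[t]$. Finally $u(g)\equiv u(1)=0$ modulo $1-\zeta$, so $F\equiv t^{|P|}$ modulo $\ell$.
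\end{proof}

The next theorem is the central estimate of the paper.

\begin{theorem}\label{t:gerbe}
Let $\sG$ be a finite gerbe over a field $\kappa$ with $\operatorname{char}\kappa\ne\ell$ and $\cd(\kappa)<\infty$. Let $N$ be a vector bundle of rank $r$ on $\sG$. Suppose that no element of order $\ell$ in the stabilizer acts trivially on $N$. Then $K(\sG)$ has level at most $\cd(\kappa)+r$.
\end{theorem}

\begin{proof}
We use induction on the order of the stabilizer, for all fields and bundles at once. The gerbes $\sP\to\sG$ of Proposition \ref{p:induction} have stabilizers contained in that of $\sG$. By \eqref{e:cd} their ground fields have cohomological dimension at most $\cd(\kappa)$. Pulling back $N$, we may therefore assume that the stabilizer is an $\ell$-group $P$. It then acts faithfully on $N$.

If $P$ is trivial, the claim is Theorem \ref{t:fields}(i). Otherwise replace $N$ by $N/N^P$, which does not increase the rank. Since $|P|$ is invertible, the new bundle is still faithful and has no invariants. So $N^P=0$ and $r\ge1$.

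Let $\sV$ be the total space of $N$, and $\sU$ the complement of the zero section. Pullback gives $K(\sG)\simeq K(\sV)$ by \cite[Theorem 4.1]{T2}. By the Koszul resolution, the localization sequence of the zero section becomes
\[
K(\sG)\xrightarrow{\ u\ }K(\sG)\longrightarrow K(\sU),\qquad u=\sum_i(-1)^i[\Lambda^iN^\vee].
\]
The class $u$ has rank zero because $r\ge1$. By Lemmas \ref{l:euler} and \ref{l:nilpotent}, it suffices to show that $K(\sU)$ has level at most $\cd(\kappa)+r$.

The stack $\sU$ is smooth of dimension $r$ over $\kappa$. It is an orbifold, since each non-trivial element of $P$ fixes a proper subspace of the fibre of $N$. Let $y$ be a point of $\sU$. Its stabilizer is the stabilizer of a non-zero vector, so it is a proper subgroup of $P$. By Lemma \ref{l:normal}, the induction hypothesis applies to $\sG_y$ and $N_y$. Hence $K(\sG_y)$ has level at most
\[
\cd(\kappa(y))+\codim y\le\cd(\kappa)+\trdeg(\kappa(y)/\kappa)+\codim y=\cd(\kappa)+r.
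\]
Lemma \ref{l:devissage} completes the proof.
\end{proof}

\subsection{Affine stabilizers}

For a stabilizer of positive dimension the Euler class need not be nilpotent. We reduce to the finite case one simple object at a time.

\begin{theorem}\label{t:affine}
Let $\kappa$ be a field of characteristic zero with $\cd(\kappa)<\infty$. Let $\sG$ be a gerbe of finite type over $\kappa$ with affine stabilizer $H$. Let $N$ be a vector bundle of rank $r$ on $\sG$ on which $H$ acts with unipotent kernel. Then $K(\sG)$ has level at most $\cd(\kappa)+r$.
\end{theorem}

\begin{proof}
By \eqref{e:simple} it is enough to bound the level of $K(D)$, where $D=\End S$ and $S$ is simple. We construct a finite gerbe $\sG'$ over $\kappa$, a faithful bundle of rank $r$ on it, and an object $S'$ with $\End S'\cong D$. The category $\Coh\sG'$ is semisimple, so $S'$ is simple and $K(D)$ is a summand of $K(\sG')$. Theorem \ref{t:gerbe} then applies.

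Throughout we use that $\End(S)\otimes_\kappa\bar\kappa=\End_H(V)$, where $V$ is the geometric fibre of $S$.

\emph{Step 1.} Let $\sG_1$ be the stack of objects of $\sG$ together with a Borel subgroup of the identity component of their automorphism group. Borel subgroups exist and are conjugate locally, so $\sG_1$ is a gerbe over $\kappa$. Its stabilizer is the normalizer $H_1$ of a Borel subgroup $B\subset H^0$, and we have $H_1\cap H^0=B$ and $H_1H^0=H$. Let $U$ be the unipotent radical of $B$. Dividing the automorphism groups in $\sG_1$ by their unipotent radicals gives a gerbe $\sG_2$ with stabilizer $H_2=H_1/U$. The identity component of $H_2$ is the torus $T=B/U$. Sheaves on $\sG_2$ are the sheaves on $\sG_1$ on which $U$ acts trivially.

The invariants of the unipotent radical of $H$ form a non-zero subobject of $S$, so this radical acts trivially on $V$. Highest weight theory now gives $\End_{H^0}(V)=\End_T(V^U)$. Taking invariants under $H_1$, we get $\End_H(V)=\End_{H_2}(V^U)$. Thus the object $S_2=(S|_{\sG_1})^U$ of $\Coh\sG_2$ has endomorphism algebra $D$.

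Filter $N|_{\sG_1}$ by iterated $U$-invariants. The associated graded bundle descends to a bundle $N_2$ of rank $r$ on $\sG_2$. The kernel of the action of $H_1$ on $N_2$ acts unipotently on $N$, with unipotent kernel. So it is a unipotent normal subgroup of $H_1$. In characteristic zero such a subgroup is connected, hence contained in $U$. Therefore $H_2$ acts faithfully on $N_2$.

\emph{Step 2.} Dividing the automorphism groups in $\sG_2$ by their identity components gives a finite gerbe $\sG_3$. The map $\sG_2\to\sG_3$ is a gerbe banded by a torus $\sT$ over $\sG_3$ with fibre $T$. Its class lies in $H^2(\sG_3,\sT)$. This is the cohomology of a profinite group with coefficients in the discrete module $T(\bar\kappa)$, so it is a torsion group. If $n$ kills the class, the Kummer sequence lifts it to $H^2(\sG_3,\sT[n])$.

A lift is a finite gerbe $\sG'$ over $\kappa$ with a map $\sG'\to\sG_2$. Its stabilizer is a subgroup $H'\subset H_2$ with $H'\cap T=T[n]$ and $H'T=H_2$. Choose $n$ so large that distinct weights of $T$ on $V^U$ remain distinct on $T[n]$. An endomorphism of $V^U$ commuting with $H'$ then commutes with $T$, hence with $H_2$. So the pullback $S'$ of $S_2$ has $\End S'\cong D$. The pullback of $N_2$ is faithful of rank $r$.
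\end{proof}

\section{Orbifolds and quotient stacks}\label{s:stacks}

\subsection{Main theorems}

\begin{theorem}\label{t:orbifold}
Let $\sX$ be an orbifold on which $\ell$ is invertible. Suppose that $\cd(\kappa(x))+\codim x\le e$ for all points $x$. Then for every $\nu$ the map
\[
K_n(\sX;\ZZ/\ell^\nu)\longrightarrow\pi_nL\bigl(K(\sX)/\ell^\nu\bigr)
\]
is bijective for $n\ge e-1$ and injective for $n=e-2$. If $\sX$ has Krull dimension $d$, one can take
\begin{enumerate}[(i)]
\item $e=d+\cd(k)$, if $\sX$ is of finite type over a field $k$;
\item $e=d+1$, if $\sX$ is of finite type over $\ZZ[1/\ell]$ with $\ell$ odd, or over $\ZZ[1/2,\sqrt{-1}]$ with $\ell=2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{l:normal} and Theorem \ref{t:gerbe}, every $K(\sG_x)$ has level at most $e$. Lemma \ref{l:devissage} gives the same bound for $K(\sX)$.

Let the closure of $x$ have Krull dimension $t$, so that $t+\codim x\le d$. In case (i) we have $\cd(\kappa(x))\le\cd(k)+t$ by \eqref{e:cd}. In case (ii), the field $\kappa(x)$ has transcendence degree $t$ over a finite field, or $t-1$ over a number field of cohomological $\ell$-dimension $2$. Either way $\cd(\kappa(x))\le t+1$.
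\end{proof}

A faithful action of a group of positive dimension need not be generically free. In the next proof we therefore use the cotangent bundle of $X$ in place of the conormal bundle.

\begin{theorem}\label{t:groups}
Let $k$ be a field of characteristic zero with $\cd(k)<\infty$. Let a linear algebraic group $G$ over $k$ act faithfully on a smooth, geometrically connected variety $X$ of dimension $d$. Then $K^G(X)$ has level at most $d+\cd(k)$.
\end{theorem}

\begin{proof}
Let $x$ be a point of $[X/G]$. Put $\kappa=\kappa(x)$ and $t=\trdeg(\kappa/k)$. By Lemma \ref{l:devissage}, Theorem \ref{t:affine} and \eqref{e:cd}, it suffices to find a bundle of rank $d-t$ on $\sG_x$ on which the stabilizer acts with unipotent kernel.

Let $Z=X\times_{[X/G]}\sG_x$. It is a limit of open subschemes of a closed subscheme of $X$. It is also a $G$-torsor over $\sG_x$, so it is smooth over $\kappa$. We obtain a surjection and an injection of equivariant sheaves
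\[
\Omega_{X/k}|_Z\twoheadrightarrow\Omega_{Z/k}\hookleftarrow\Omega_{\kappa/k}\otimes_\kappa\sO_Z.
\]
Let $\Omega$ be the bundle of rank $d$ on $\sG_x$ defined by $\Omega_{X/k}|_Z$. These maps give subbundles $\Omega''\subset\Omega'\subset\Omega$ with $\Omega'/\Omega''\cong\sO^{\oplus t}$. Put $N=\Omega''\oplus\Omega/\Omega'$, a bundle of rank $d-t$.

Choose $z\in Z(\bar\kappa)$. Let $H$ be its stabilizer and $(R,\fm)$ the local ring of $X_{\bar\kappa}$ at $z$. The kernels of the actions of $H$ on the rings $R/\fm^i$ form a descending chain of closed subgroups. Their intersection acts trivially on $R$, hence on the integral variety $X_{\bar\kappa}$, so it is trivial. Thus $H$ acts faithfully on some $R/\fm^i$. The kernel of the action of $H$ on $N$ acts unipotently on $\fm/\fm^2$, hence on $R/\fm^i$. So this kernel is unipotent.
\end{proof}

\begin{remark}\label{r:kernel}
Both proofs bound the level of every residual gerbe. So the same bounds hold for the $G$-theory of any locally closed substack, however singular.

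If the action in Theorem \ref{t:groups} has a kernel, choose a representation $W$ of $G$ that is faithful on the kernel. Applying the theorem to $X\times W$ shows that $K^G(X)$ has level at most $d+\dim W+\cd(k)$.

For connected $G$ over $\CC$ the kernel causes no loss. Indeed $K^G(X)$ is a retract of $K^T(X)$ for a maximal torus $T$, see \cite{T3}. If $T_0\subset T$ is the kernel of the action, every character of $T_0$ extends to $T$. Hence $K^T(X)$ is a sum of copies of $K^{T/T_0}(X)$.
\end{remark}

\subsection{The residue characteristic}

At the characteristic we need neither regularity nor faithfulness.

\begin{theorem}\label{t:p}
Let $\sZ$ be a Deligne--Mumford stack of finite type and dimension $d$ over a perfect field of characteristic $p$. Then $K'_n(\sZ;\ZZ/p^\nu)=0$ for all $n>d$.
\end{theorem}

\begin{proof}
We may assume $\nu=1$. Take $\ell=p$ and $h(E)=\pi_n(E/p)$. By Lemma \ref{l:devissage} and Proposition \ref{p:induction}, it suffices to show that $h(K(\sP))=0$ for a gerbe $\sP$ whose stabilizer $P$ is a $p$-group, over a separable algebraic extension $\lambda$ of some $\kappa(x)$. A non-zero representation of $P$ in characteristic $p$ has non-zero invariants, so $P$ acts trivially on every simple object. By Galois descent the only simple object is $\sO$, and $K(\sP)\simeq K(\lambda)$. Since $[\lambda:\lambda^p]\le p^d$, Theorem \ref{t:fields}(ii) applies.
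\end{proof}

\begin{corollary}\label{c:arithmetic}
Let $\sX$ be an orbifold of Krull dimension $d$, flat and of finite type over $\ZZ$. If $\ell=2$, assume that it is defined over $\ZZ[\sqrt{-1}]$. Then $K(\sX)$ has level at most $d+2$.
\end{corollary}

\begin{proof}
The fibre $\sZ$ over $\ell$ has dimension at most $d-1$. By Theorem \ref{t:p}, the spectrum $K'(\sZ)/\ell$ has no homotopy in degrees $\ge d$. So its Bott inversion vanishes, and $K'(\sZ)$ has level at most $d+2$. The complement of $\sZ$ is covered by Theorem \ref{t:orbifold}(ii). Now use the localization sequence.
\end{proof}

\begin{example}
For $g\ge3$, the stack $\overline{\mathcal M}_g$ of stable curves over $\ZZ$ is an orbifold of Krull dimension $3g-2$, with wild stabilizers. For every odd $\ell$, its $K$-theory modulo $\ell^\nu$ agrees with the Bott inverted theory in degrees $n\ge3g-1$.
\end{example}

\section{An application to the equivariant $K$-theory of complex varieties}\label{s:complex}

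Let $G$ be a complex linear algebraic group with maximal compact subgroup $M$. Let $X$ be a smooth connected $G$-variety of dimension $d$ with an equivariant ample line bundle. We write $KU_M(X)$ for the equivariant topological $K$-theory of $X(\CC)$. Thomason's theorem says that the comparison map induces an equivalence
\begin{equation}\label{e:thomason}
L\bigl(K^G(X)/\ell^\nu\bigr)\simeq KU_M(X)/\ell^\nu .
\end{equation}
See \cite{T3}. In this form it also follows from the topological comparison theorem of \cite{HP} together with \cite{AH}; neither side changes when $G$ is replaced by a Levi subgroup.

\begin{theorem}\label{t:topological}
If $G$ acts faithfully, then for every $m\ge1$ the map
\[
K_n^G(X;\ZZ/m)\longrightarrow KU_M^{-n}(X;\ZZ/m)
\]
is bijective for $n\ge d-1$ and injective for $n=d-2$.
\end{theorem}

\begin{proof}
We may assume that $m=\ell^\nu$. Combine \eqref{e:thomason} with Theorem \ref{t:groups}, where $\cd(\CC)=0$.
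\end{proof}

The range cannot be enlarged, even for the trivial group. On $\Gm^d$, the product of the $d$ coordinate classes divided by the Bott element is a topological class of degree $d-2$ that is not algebraic.

We now pass to integral coefficients, by the method that Pedrini and Weibel \cite{PW} used for the trivial group.

\begin{theorem}\label{t:integral}
Let a finite group $G$ act faithfully on a smooth connected projective complex variety $X$ of dimension $d$. For $n\ge\max(1,d-2)$ there is a canonical isomorphism
\[
\Tors K_n^G(X)\cong KU_G^{-n-1}(X;\QQ/\ZZ),
\]
and there is an isomorphism of abelian groups
\[
K_n^G(X)\cong\bigoplus_{[g]}\bigl(K_n(X^g)\otimes\QQ\bigr)^{C(g)}\oplus(\QQ/\ZZ)^{b}\oplus\Tors KU_G^{-n}(X).
\]
Here $[g]$ runs over the conjugacy classes of $G$, the last summand is finite, and
\[
b=\sum_{[g]}\ \sum_{j\equiv n+1\ (\mathrm{mod}\ 2)}\dim H^j\bigl(X^g/C(g);\QQ\bigr).
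\]
\end{theorem}

\begin{proof}
The groups $KU_G^*(X)$ are finitely generated. By \cite{AS}, restriction to the pairs $(X^g,\langle g\rangle)$ followed by evaluation of characters at $g$ gives
\begin{equation}\label{e:AS}
KU_G^*(X)\otimes\CC\cong\bigoplus_{[g]}\bigl(KU^*(X^g)\otimes\CC\bigr)^{C(g)}.
\end{equation}
In particular $b$ is the rank of $KU_G^{-n-1}(X)$.

We first check that $K_n^G(X)\to KU_G^{-n}(X)$ has finite image for $n\ge1$. The comparison map commutes with restriction, and with the decomposition of $\langle g\rangle$-bundles on $X^g$ into eigenbundles. So \eqref{e:AS} reduces the claim to the map $K_n(Z)\to KU^{-n}(Z)$ for a smooth projective $Z$. There it is known \cite{PW}: the components of the Chern character are rational classes in $F^iH^{2i-n}(Z)$, and such classes vanish for $n\ge1$.

Now let $n\ge\max(1,d-2)$. By Theorem \ref{t:topological} the composite
\[
K_n^G(X)\otimes\QQ/\ZZ\longrightarrow K_n^G(X;\QQ/\ZZ)\longrightarrow KU_G^{-n}(X;\QQ/\ZZ)
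\]
is injective. It factors through $\Tors KU_G^{-n}(X)\otimes\QQ/\ZZ=0$. Hence $K_n^G(X)\otimes\QQ/\ZZ=0$, which means that the quotient of $K_n^G(X)$ by its torsion subgroup is $K_n^G(X)\otimes\QQ$.

The same vanishing in degree $n+1$ shows that the Bockstein map identifies $K_{n+1}^G(X;\QQ/\ZZ)$ with $\Tors K_n^G(X)$. Since $n+1\ge d-1$, Theorem \ref{t:topological} gives the first isomorphism of the statement. By universal coefficients this group is $(\QQ/\ZZ)^b\oplus\Tors KU_G^{-n}(X)$.

A $\QQ$-vector space has no non-split extension by a divisible group or by a finite group. So the torsion subgroup is a direct summand of $K_n^G(X)$. Finally, by \cite{V}, the analogue of \eqref{e:AS} holds for $K_n^G(X)\otimes\CC$. Hence the $\QQ$-vector spaces $K_n^G(X)\otimes\QQ$ and $\bigoplus_{[g]}(K_n(X^g)\otimes\QQ)^{C(g)}$ have the same dimension.
\end{proof}

Suslin \cite{Su} conjectured that $SK_1(D)=0$ for a central division algebra $D$ over a field of cohomological dimension at most three. This conjecture stands in the way of dropping faithfulness.

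\begin{proposition}\label{p:suslin}
Suppose that the conclusion of Theorem \ref{t:topological} holds for all actions of finite groups on smooth affine threefolds, faithful or not. Then $SK_1(D)=0$ for every central division algebra $D$ over the function field $F$ of a complex threefold.
\end{proposition}

\begin{proof}
By Example \ref{ex:heisenberg}, the spectrum $K(D)$ is a summand of the colimit of the spectra $K^G(\widetilde Y)$, as $Y$ runs over smaller and smaller affine models of $F$. We may replace $\widetilde Y$ by a connected component and $G$ by its stabilizer. So the hypothesis implies that $K(D)$ has level at most $3$ for every $\ell$. So does $K(F)$.

Put $A=\QQ_\ell/\ZZ_\ell$. Bott inverted $K$-theory of $D$ has a Galois descent spectral sequence with coefficients $A(i)$ in degree $2i$; see \cite{CM}. As $\cd(F)\le3$, we get an exact sequence
\[
H^2(F,A(2))\longrightarrow K_2(D;A)\longrightarrow K_2(D\otimes_F\bar F;A),
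\]
and likewise with $F$ in place of $D$. The map $K(F)\to K(D)$ acts on the first term as multiplication by the degree of $D$. This is surjective, because $H^2(F,A(2))=K_2(F)\otimes A$ by \cite{MS}.

The group $SK_1(D)$ is torsion. Let $s$ be an $\ell$-primary element of it, and write $s$ as the Bockstein of $y\in K_2(D;A)$. Over $\bar F$ the element $s$ vanishes and the Bockstein is injective, so $y$ vanishes over $\bar F$. By the previous paragraph, $y$ comes from some $y'\in K_2(F;A)$ that vanishes over $\bar F$. The Bockstein of $y'$ is an element of $F^\times$ that becomes trivial in $\bar F^\times$. Hence it is trivial, and so is $s$.
\end{proof}

We close with a computation in which the quotient is singular, so that the root stack formula of \cite{DK} does not apply.

\begin{example}
Let $G=\{\pm1\}$ act on a complex abelian variety $X$ of dimension $d\ge2$, and let $\sigma$ be the real sign representation. As a $G$-space, $X(\CC)$ is a product of $2d$ copies of the circle $S^\sigma$. So it splits stably into spheres $S^{j\sigma}$, with multiplicities $\binom{2d}{j}$.

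For even $j$, the reduced $KU_G$-theory of $S^{j\sigma}$ is $\ZZ^2$, by Bott periodicity. For odd $j$ it is $\ZZ$, by the cofibre sequence $G_+\to S^0\to S^\sigma$. In both cases it lies in even degree. Therefore $KU_G^0(X)$ is free of rank $3\cdot2^{2d-1}$ and $KU_G^1(X)=0$.

Let $n\ge\max(1,d-2)$. By Theorem \ref{t:integral}, the group $K_n^G(X)$ is uniquely divisible if $n$ is even. If $n$ is odd, it is the sum of a uniquely divisible group and $(\QQ/\ZZ)^{3\cdot2^{2d-1}}$.
\end{example}

\end{document}
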